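# Non-interpenetration in nonlinear membrane theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the membrane Γ-limit of three-dimensional nonlinear elasticity under the constraint of global injectivity, for every growth exponent $p>2$ and without higher-gradient regularization. The limit is the Le Dret–Raoult energy restricted to uniform limits of embeddings. The main step is to show that a $W^{1,p}$ map from a surface to $\mathbb R^3$ that is a uniform limit of embeddings is also a strong $W^{1,p}$ limit of piecewise linear embeddings.

## 1. Results

Let $\omega\subset\mathbb R^2$ be a bounded Lipschitz domain, $\Omega=\omega\times(0,1)$, and $2<p<\infty$. Let $W:\mathbb R^{3\times3}\to[0,\infty]$ be finite and continuous on $\{\det F>0\}$ and infinite elsewhere. Assume
$$W(RF)=W(F)\ \ (R\in SO(3)),\qquad W(F)\ge c|F|^p-C,\qquad W(F)\le C(1+|F|^p)\ \text{ if }\det F=1 .$$
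Any rate of blow-up as $\det F\to0$ is allowed. Set
$$\mathcal E_h(y)=\int_\Omega W(\partial_1y\,|\,\partial_2y\,|\,h^{-1}\partial_3y)\,dx$$
if $y\in W^{1,p}(\Omega;\mathbb R^3)$ is continuous and **injective** on $\Omega$, and $\mathcal E_h(y)=\infty$ otherwise. Let $W_0(A)=\inf_bW(A|b)$, and let $QW_0$ be the largest finite quasiconvex function below $W_0$.

### Previous work

Without injectivity, the Γ-limit is $\int QW_0(\nabla y)$. This is due to Le Dret and Raoult [LR] for finite $W$, and to Anza Hafsa and Mandallena [AM] under the constraint $\det>0$. These limits let the film pass through itself.

Pantz [Pa] proposed limits of embeddings as the admissible class. Olbermann and Runa [OR] found a necessary condition at lower energy scalings. Injective Γ-limits for plates are known in nearly rigid regimes [Br, BK]. In the membrane regime, Davoli, Kružík, Piovano and Stefanelli [DKPS] add a second-gradient term and construct recovery sequences under extra injectivity hypotheses. They point out that films lack a counterpart of the Ciarlet–Nečas condition.

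Benešová, Campbell, Hencl and Kružík [BCHK] solved the problem for planar rods by showing that weak and strong limits of injective curves coincide. They pose the corresponding question for maps $\mathbb R^2\to\mathbb R^3$ as an open problem [BCHK, §3]. For maps $\mathbb R^2\to\mathbb R^2$ see [IO, DP].

A recent preprint [OA] approximates Sobolev homeomorphisms between three-dimensional domains by diffeomorphisms. Its theorem does not address non-injective limits or singular energies.

### New results

Let $\mathcal N(\omega)$ be the set of $y\in W^{1,p}(\omega;\mathbb R^3)$ that are locally uniform limits of continuous injective maps $\omega\to\mathbb R^3$. No regularity is required of the approximating maps. We write PL for piecewise linear.

**Theorem A.** *For $y\in W^{1,p}(\omega;\mathbb R^3)$ the following are equivalent:*

1. *$y\in\mathcal N(\omega)$.*
2. *$y$ is a weak $W^{1,p}$ limit of injective maps.*
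3. *$y$ is a strong $W^{1,p}(\omega)$ limit of PL embeddings of polygonal neighbourhoods of $\bar\omega$.*

**Theorem B.** *As $h\to0$, $\mathcal E_h$ Γ-converges in $L^p(\Omega;\mathbb R^3)$ to*
$$\mathcal E_0(y)=\begin{cases}\displaystyle\int_\omega QW_0(\nabla y)\,dx&\text{if }\partial_3y=0\text{ and }y\in\mathcal N(\omega),\\ \infty&\text{otherwise.}\end{cases}$$
*Sequences with bounded energy and bounded mean are weakly precompact in $W^{1,p}$.*

Theorem A answers the problem of [BCHK] for $p>2$. Theorem B says that injectivity changes the domain of the membrane energy but not its density. Nothing is assumed about the contact set, the number of layers in contact, or the rank of $\nabla y$.

**Remarks.**

(a) The fold $(|x_1|,x_2,0)$ belongs to $\mathcal N(\omega)$. A transversal self-crossing does not, because near it there are two disjoint discs whose boundaries have linked images.

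(b) Suppose $W(F)\ge c(\det F)^{-q}-C$ with $3/p+1/q<1/2$. Then finite-energy maps have distortion in $L^s$ for some $s>2$, so they are open [VM]. In that case injectivity on $\Omega$ is equivalent to the Ciarlet–Nečas condition.

(c) Continuous loads can be added in Theorem B. We do not treat $p\le2$, Dirichlet conditions, or the magnetic terms of [DKPS].

The proof of Theorem A collapses thin strips in the target, following ideas of Matoušek [Ma] and Alberti–Csörnyei–Preiss [ACP]. The map then consists of nearly affine triangles and a part with values in a graph. We re-embed that part by a surgery modelled on Stallings folds [St]. Thin bands, two-complexes and walls also appear in [OA], but we use no result from that work. The density in Theorem B is identified using a theorem of Petrunin and Stadler [PS] on saddle maps.

## 2. Preliminaries

We use standard PL topology [RS]: general position, collars, handles, and the Schoenflies theorems in dimensions two and three.

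Let $S$ be a closed oriented surface glued from Euclidean triangles. Let $\mathcal U$ be the set of maps in $W^{1,p}(S;\mathbb R^3)$ that are uniform limits of PL embeddings. Let $\mathcal S$ be the $W^{1,p}$ closure of the PL embeddings.

**Theorem A′.** $\mathcal U=\mathcal S$.

We use four facts.

**(P1)** A topological embedding in $\mathbb R^3$ of a compact surface, with or without boundary, is a uniform limit of PL embeddings (Bing [Bi]). Hence if $y\in\mathcal U$, $\Phi$ is a uniform limit of embeddings near $y(S)$, and $\Phi\circ y\in W^{1,p}$, then $\Phi\circ y\in\mathcal U$.

**(P2)** Let $\Theta$ be PL. Suppose $y_n\to y$ uniformly and $\nabla y_n\to\nabla y$ in measure on a set $A$. Then $\nabla(\Theta\circ y_n)\to\nabla(\Theta\circ y)$ in measure on $A$. Indeed, PL functions are locally lattice combinations of affine ones. For $\Theta(t)=|t|$ the claim holds because $\nabla y=0$ a.e. on $\{y=0\}$.

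Call a PL map $\Theta$ a *collapse* if $(1-t)\Theta+t\,\mathrm{id}$ is a homeomorphism for $0<t\le1$. It follows that composition with a collapse of $\mathbb R^3$ preserves $\mathcal S$.

**(P3)** Let $u$ be an $\mathbb R^2$-valued PL function of $y\in W^{1,p}(S)$. Since $p>2$, the area formula and Lusin's property (N) show that a.e. $z$ is a *regular value*. This means that $u^{-1}(z)$ is finite, and that each of its points lies inside a flat triangle, is an $L^p$-Lebesgue point of $\nabla y$ and $\nabla u$, and has $\det\nabla u\ne0$. Both maps are differentiable at such points.

**(P4)** A simplex-preserving map of a skeleton of a triangulation of $\mathbb R^3$ extends to $\mathbb R^3$ by coning from barycentres. Coning preserves PL maps, homeomorphisms, collapses and uniform limits.

*Proof of Theorem A from Theorem A′.* The implications 3⇒2⇒1 are clear. Let $y\in\mathcal N(\omega)$, and let $\omega'\subset\omega$ be a compact polygonal subsurface with double $S$. By (P1), $y|_{\omega'}$ is a uniform limit of PL embeddings.

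Each such embedding extends to a PL embedding $Y$ of $\omega'\times[0,1]$. Take a PL function $\rho\ge0$ vanishing exactly on $\partial\omega'$. Using $Y(x,0)$ on one copy of $\omega'$ and $Y(x,\varepsilon\rho(x))$ on the other gives an embedding of $S$. So the doubled map lies in $\mathcal U=\mathcal S$, and $y|_{\omega'}$ is a strong limit of PL embeddings.

Finally, let $\varphi_t=\mathrm{id}+t\xi$, where $\xi$ is a compactly supported PL vector field pointing strictly into $\omega$ along $\partial\omega$. For small $t>0$, $\varphi_t$ is a PL homeomorphism with $\varphi_t(\bar\omega)\subset\omega$, and $y\circ\varphi_t\to y$ in $W^{1,p}(\omega)$. Choose $\omega'$ containing a neighbourhood of $\varphi_t(\bar\omega)$ and compose. ∎

## 3. Collapsing strips

A *horizontal strip* of thickness $\delta$ is a set $\{\varphi(z_1)<z_2<\varphi(z_1)+\delta\}$ with $\varphi$ PL and 1-Lipschitz. Vertical strips are defined symmetrically. The *$\delta$-lattice* consists of squares of side $\delta$, each cut into four triangles by its diagonals.

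Order the squares by $(i,j)\prec(i',j')$ if $j'-j>|i'-i|$. Any $N$ squares include a chain or an antichain of size at least $\sqrt N$. For an antichain, prescribe $\varphi(i\delta)=(j-1)\delta$ and extend with slopes $0,\pm1$. Chains are treated symmetrically. This gives:

$(*)$ *Among any $N$ lattice squares, at least $\sqrt N$ lie in one closed strip of thickness $3\delta$ that is a union of lattice triangles.*

**Lemma 1.** *Let $\varphi_1,\dots,\varphi_m$ be $L$-Lipschitz PL functions on $\mathbb R^k$. There is a PL function $w(z',s)$, $L$-Lipschitz in $z'$, with $0\le w\le m\delta$ and $0\le\partial_sw\le1$, such that $\partial_sw=1$ on each set $\{\varphi_i<s<\varphi_i+\delta\}$.*

*Proof.* Sort the $\varphi_i$ pointwise. Then replace $\varphi_i$ successively by $\max(\varphi_i,\varphi_{i-1}+\delta)$. The new strips are disjoint, and their closures cover the old ones. Take $w=\sum_i\min\{(s-\varphi_i)_+,\delta\}$. ∎

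**Lemma 2** (after [Ma]). *Let $P$ be a square of side $l>24\nu$ made of lattice squares, with $\nu/\delta\in\mathbb N$. Mark triangles of total area at most $\nu^2$. There is a PL map $\Psi$ of $P$ onto a square $P'$ of side $l-24\nu$, also made of lattice squares, such that:*

- *$\Psi$ is 1-Lipschitz for the maximum norm $|\cdot|_\infty$, and $|\Psi-\mathrm{id}|_\infty\le24\nu$;*
- *$\Psi$ is a uniform limit of homeomorphisms $P\to P'$ taking sides to corresponding sides;*
- *the preimage of each open triangle of $P'$ is one unmarked open triangle, on which $\Psi$ is a translation.*

*Proof.* Suppose $N$ marked triangles remain in the current rectangle. By $(*)$, some strip contains at least $\sqrt N/2$ of them; say it is horizontal. Truncate $\varphi$ so that the strip stays in the rectangle, and apply
$$z\mapsto\big(z_1,\ \operatorname{median}\{z_2-3\delta,\ \varphi(z_1),\ z_2\}\big).$$
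This map is 1-Lipschitz for $|\cdot|_\infty$ and is a limit of homeomorphisms onto a shorter rectangle. It sends the strip into the 1-skeleton and translates all other triangles.

Each step decreases $\sqrt N$ by at least $1/4$. Initially $N\le4\nu^2/\delta^2$, so at most $8\nu/\delta$ steps are needed. Add further steps until there are exactly $8\nu/\delta$ in each direction. ∎

The maximum norm is not strictly convex, so Lemma 2 alone will not give strong convergence. The next lemma repairs this.

Let $V\subset S$ and $O\subset\mathbb R^2$ be open, and let $u\in W^{1,p}(V;O)$ be bounded. Call a sequence $u_n$ *dominated* if, on each compact subset of $V$, it is eventually defined, converges uniformly to $u$, and satisfies
$$|\partial_\xi u_n|_\infty\le|\partial_\xi u|_\infty+e_n\quad\text{for all unit }\xi,\qquad e_n\to0\text{ in }L^p .$$
Weak convergence together with this norm bound gives
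$$\partial_\xi u_n^i\to\partial_\xi u^i\quad\text{in measure on }\{|\partial_\xi u^i|=|\partial_\xi u|_\infty\}.\tag{1}$$

**Lemma 3.** *For each $\varepsilon>0$ there are a set $Z$ with $|Z|<\varepsilon$ and a collapse $\Theta$ of $\mathbb R^2$ with the following properties. It is the identity outside a compact subset of $O$, its Lipschitz constant is bounded by an absolute constant, and $\|\Theta\circ u-u\|_{1,p}<\varepsilon$. For every dominated sequence, $\nabla(\Theta\circ u_n)\to\nabla(\Theta\circ u)$ in measure on $V\setminus Z$.*

*Proof.* Let $Z_i$ be the set where $\nabla u$ has rank one and its $i$-th row is strictly the longer. Outside $Z_2$, the identity $|\partial_\xi u^1|=|\partial_\xi u|_\infty$ holds for a nonempty open set of directions. Applying (1) to countably many directions, we get $\nabla u_n^1\to\nabla u^1$ in measure outside $Z_2$. Likewise $\nabla u_n^2\to\nabla u^2$ in measure outside $Z_1$.

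The image $\mu$ under $u$ of area measure on $Z_1\cup Z_2$ is singular. Choose a compact null set $E\subset O$ carrying all but $\varepsilon/2$ of $\mu$. It meets $o(\delta^{-2})$ lattice squares. Repeated use of $(*)$ therefore covers it by open strips of total thickness $o(1)$.

Choose a sequence of such covers with summable total thicknesses. Every point of $E$ lies in infinitely many horizontal strips or in infinitely many vertical ones. Hence there are disjoint compact sets $A_1,A_2\subset E$ carrying all but less than $\varepsilon$ of $\mu$, such that $A_1$ has finite covers by horizontal strips of arbitrarily small total thickness, and $A_2$ has such covers by vertical strips.

Refine these covers to strips of equal thickness and apply Lemma 1. We obtain PL functions $w_k\to0$ uniformly, with $|\partial_iw_k|\le1$ and $\partial_2w_k=1$ near $A_1$. Replace $w_k$ by $\min(w_k,\rho)$, where $\rho\ge0$ is a fixed 1-Lipschitz PL function, positive on $A_1$ and supported near it. The stated properties persist for large $k$, and $w_k\circ u\rightharpoonup0$ in $W^{1,p}$.

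On $u^{-1}(A_1)$ we have
$$\nabla(w_k\circ u)\cdot\nabla u^2\ge|\nabla u^2|\,(|\nabla u^2|-|\nabla u^1|).$$
Weak convergence therefore forces $|Z_2\cap u^{-1}(A_1)|=0$.

By Mazur's lemma, some convex combination $w$ of the $w_k$ satisfies $\|w\circ u\|_{1,p}<\varepsilon/2$. Construct $w'$ symmetrically for $A_2$, with disjoint support. Then
$$\Theta(z)=(z_1-w'(z),\,z_2-w(z))$$
is a collapse. Near $A_1$ it depends locally on $z_1$ alone, and $\nabla u_n^1$ converges in measure on $u^{-1}(A_1)$. The symmetric statement holds for $A_2$. By (P2), the lemma holds with $Z=(Z_1\cup Z_2)\setminus u^{-1}(A_1\cup A_2)$. ∎

## 4. The topological step

Let $K$ be a finite connected 2-dimensional subcomplex of a triangulation of $\mathbb R^3$. Suppose its simplices have diameter at most $d$, and let $K^1$ be its 1-skeleton. Let $D_1,\dots,D_m\subset S$ be disjoint flat triangles, and put $S_1=S\setminus\bigcup\operatorname{int}D_j$. We write $\partial_\tau$ for the derivative along a curve.

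**Proposition 4.** *Let $y\in\mathcal U$ and $0<\theta<1$. Suppose $y(S_1)\subset K^1$ and $y(D_j)\subset\sigma_j$ for triangles $\sigma_j$ of $K$, not necessarily distinct. Assume:*

**(H1)** *The map $y:\partial D_j\to\partial\sigma_j$ is in $W^{1,p}$ and has degree $\pm1$. The points of $D_j$ mapped to the barycentre of $\sigma_j$ lie in one continuum of $D_j\cap y^{-1}(\operatorname{int}\sigma_j)$.*

**(H2)** *Each edge $e$ has a subset of length greater than $(1-\theta)|e|$ whose points have exactly one preimage on each $\partial D_j$ with $e\subset\sigma_j$.*

*Then for every $\varepsilon>0$ there are a PL map $y'\in\mathcal S$ with values in $K$ and a Borel function $\lambda:S_1\to[0,(1-\theta)^{-1}]$ such that:*

1. *$\|y'-y\|_\infty\le Cd$, with $C$ absolute.*
2. *$\|\nabla y'-\lambda\nabla y\|_{L^p(S_1)}+\|\partial_\tau y'-\lambda\partial_\tau y\|_{L^p(\partial S_1)}<\varepsilon$. Where $\lambda\ne0$, the values of $y$ and $y'$ lie on a common edge.*
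3. *$y'$ maps $\partial D_j$ monotonically once around $\partial\sigma_j$. On $D_j$ it is the cone over this map, taking barycentre to barycentre.*

### 4.1 Handles

Write $b_v$ for the barycentric coordinates of $b\in\mathbb R^3$. The dual cell of a simplex $\sigma$ is
$$\sigma^*=\{b:\ b_v=\textstyle\max_wb_w\text{ for every vertex }v\text{ of }\sigma\}.$$
It is a PL ball of dimension $3-\dim\sigma$. Put $M=\bigcup_\sigma\sigma\times\sigma^*$ and $\pi(x,b)=x$.

For $0<s<1$, the map $\iota_s(x,b)=(1-s)x+sb$ is a PL homeomorphism $M\to\mathbb R^3$. To invert it at $z$, take the unique $r$ with $\sum_v\min(z_v,r)=s$, and set $sb_v=\min(z_v,r)$ and $(1-s)x_v=(z_v-r)_+$. Letting $s\to0$ gives
$$\pi\circ F\in\mathcal S\quad\text{for every PL embedding }F:S\to M.\tag{2}$$
No bound on $\nabla F$ is needed here. This is what allows us to use purely topological constructions.

The set $H=\pi^{-1}(K^1)$ is a handlebody. The set $N=\pi^{-1}(K)$ is obtained from $H$ by attaching a *plate* $\sigma\times\sigma^*\cong\sigma\times[-1,1]$ for each triangle $\sigma$ of $K$. Since $\iota_s(N)$ is a neighbourhood of $K$, the map $y$ is a uniform limit of maps $\pi\circ f$ with $f:S\to\operatorname{int}N$ a PL embedding.

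### 4.2 Re-embedding in a ball

To *re-embed* a properly embedded surface is to replace its inclusion by another proper PL embedding with the same boundary values. The two embeddings need not be isotopic.

**Lemma 5.** *Let $\Delta$ be a disc. Let $\Sigma\subset\Delta\times[-1,1]$ be a compact properly embedded PL surface whose components are planar and have nonempty boundary.*

(a) *Suppose $\Sigma$ meets $\partial\Delta\times[-1,1]$ in full vertical segments, at most two in each component. Then $\Sigma$ can be re-embedded so that each component meets $\Delta\times\{0\}$ transversally in at most one curve.*

(b) *Suppose $\Sigma$ misses $\Delta\times\{\pm1\}$. Then it can be re-embedded so that, over a smaller disc, it consists of horizontal discs, one for each component that separated the two ends.*

*Proof.* Every component separates the ball. The complementary regions are therefore the vertices of a tree $T$ whose edges are the components of $\Sigma$.

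Consider the curves cut by $\Sigma$ on an end disc in case (a), or on the lateral annulus in case (b). They also have a dual tree. Labelling each curve and region by the component or region containing it maps this tree to $T$, taking edges to edges. No two arcs have the same label.

If this map of trees is not injective, it is not locally injective. Then two curves with the same label border a common region. At least one is a circle, so their band sum through that region is a single curve. The band sum folds the two edges of the dual tree together. Repeat until the map is injective.

Now let $T_0$ be any subtree of the image that contains the labels of all regions meeting the boundary of the disc or annulus. A leaf outside $T_0$ is an empty disc, and we cap off its boundary circle. Continuing, we reach a curve system with labelled dual tree $T_0$. Performed successively in a collar, these moves trace out an embedded surface with one planar component for each curve label.

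In (a), do this from both ends, taking $T_0$ to be the intersection of the two images. The two final systems have the same pairing of arc endpoints and the same labelled nesting of circles. They are therefore isotopic relative to $\partial\Delta$. Join them by the trace of an isotopy.

In (b), take $T_0$ to be the path between the regions containing the two ends. The final circles are essential in the annulus. Isotope them to horizontal circles and fill them with horizontal discs.

In both cases each new component is connected and planar, and has the same boundary as the old component with its label. The moves respect the labels of the two sides, so the boundary orientations also agree. Hence the old and new components are PL homeomorphic relative to their boundary. ∎

### 4.3 Proof of Proposition 4

**Step 1: choosing intervals.** By Fubini's theorem, divide $S_1$ into small PL discs, called *cells*, so that $y$ is absolutely continuous on their 1-skeleton $G\supset\partial S_1$. Require the image of each cell to have intrinsic diameter in $K^1$ less than one third of the shortest edge.

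For a.e. point $t$ of an edge, $G\cap y^{-1}(t)$ is finite, avoids the vertices of $G$, and consists of Lebesgue points at which $\partial_\tau y\ne0$.

For all but countably many such $t$, no continuum in $Q\cap y^{-1}(t)$ contains three boundary points of a cell $Q$. Indeed, such a continuum separates pairwise some three points of a fixed countable dense subset of $\partial Q$. Two disjoint continua cannot both do this for the same triple.

Take $t$ with these properties in the set given by (H2). Near each preimage of $t$ in $G$, the variation of $y$ is asymptotic to its net change. So the levels attained more than once there have density zero at $t$. Consequently there are arbitrarily short intervals $I=[a,b]$, with $t$ in the interior, such that:

- (i) $G\cap y^{-1}(I)$ is a finite union of disjoint arcs, called *crossings*. Each runs from level $a$ to level $b$ and attains each of $a,t,b$ exactly once.
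- (ii) For a slightly larger interval $I^+$ and every cell $Q$, no component of $Q\cap y^{-1}(I^+)$ contains three crossings.
- (iii) If $I\subset\sigma_j$, then $\partial D_j$ contains exactly one crossing.

Property (ii) holds for short intervals because a nested intersection of continua is a continuum.

By Vitali's theorem, choose finitely many disjoint such intervals inside each edge $e$, with total length greater than $(1-\theta)|e|$. Write $t_I$ for the point associated with $I$. Below, $\kappa>0$ is small compared with all the data fixed so far.

**Step 2: straightening the plates.** Take a PL embedding $f:S\to\operatorname{int}N$ with $|\pi f-y|<\kappa$. For each triangle $\sigma$, choose a generic smaller concentric triangle $\sigma'$ whose interior contains the images of the continua in (H1).

Every component of $f^{-1}(\sigma'\times\sigma^*)$ lies in some $D_j$, and so is planar. By (H1), exactly one component in each $D_j$ with $\sigma_j=\sigma$ meets the axis over the barycentre. Its intersection number with the axis is odd. These are therefore exactly the components that separate the two ends of the plate.

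Apply Lemma 5(b). Then use an almost radial PL homeomorphism to expand the horizontal discs to the full plate, pushing the rest of the surface into a thin collar in $H$. We obtain discs $D_j'\subset\operatorname{int}D_j$ such that:

- $f(D_j')=\sigma_j\times\{h_j\}$ for some $h_j\in\sigma_j^*$;
- $f$ properly embeds $S_0=S\setminus\bigcup\operatorname{int}D_j'$ in $H$;
- $|\pi f-y|=O(\kappa)$ on $S_1$, and $\pi f(D_j)$ is within $O(\kappa)$ of $\sigma_j$.

From now on the rings $D_j\setminus\operatorname{int}D_j'$ also count as cells.

**Step 3: bands.** Choose a PL map $v:S_0\to K^1$ within $O(\kappa)$ of $\pi f$ and equal to it on $\partial S_0$. Make $v$ transversal to the endpoints of all the intervals, with the same preimages of these endpoints on $G$ as $y$ has.

Fix $I=[a,b]$. In a disc cell, the arcs of $v^{-1}(a)$ pair up the crossings, and so do the arcs of $v^{-1}(b)$. By (ii) the two pairings agree. Each pair of crossings, with its two arcs, bounds a rectangle. In a ring with $I\subset\sigma_j$, property (iii) similarly gives one rectangle joining the two boundary circles.

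The rectangles in a cell, for all the intervals, have disjoint boundaries and all reach the boundary of the cell. They are therefore disjoint. Gluing them along crossings gives disjoint *bands* $B\subset S_0$, each belonging to one interval $I$. A band is an annulus, or a rectangle with its two short sides on $\partial S_0$. It has two long sides, on which $v=a$ and $v=b$ respectively.

A curve in a band is *essential* if it is a core circle or an arc joining the short sides. A disc is *small* if it lies in the interior of one band or of one cell. Small discs contain no essential curves. Their images under $\pi f$ have diameter at most $Cd$, since every cell met by a band meets its long sides.

**Step 4: one essential curve in each band.** For each $I$, choose a generic closed interval $J$ with endpoints close to $(a+t_I)/2$ and $(t_I+b)/2$. Let $e$ be the edge containing $I$.

A component $U$ of $f^{-1}(J\times e^*)$ misses the long sides of the bands of $I$, and meets $G$ only in crossings of $I$. So $U$ lies either in one of these bands, or in the interior of a cell and outside these bands. In particular, $U$ is planar and meets $\partial S_0$ in at most two arcs.

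Apply Lemma 5(a) in $J\times e^*$. Afterwards each $U$ meets the *wall* $\Delta_I=\{t_I\}\times e^*$ in at most one curve $\gamma_U$, which separates the bottom of $U$ from its top.

Each band $B$ of $I$ contains exactly one essential $\gamma_U$. If $B$ is a rectangle, the preimage of the wall has exactly one point on each short side, so it contains exactly one arc.

If $B$ is an annulus, take a crossing $\alpha\subset B$. The curve $\gamma_U$ is homologous in $U$ to the top boundary of $U$. Its intersection number with $\alpha$ is therefore the signed number of components of $\alpha\cap U$ joining the bottom to the top. Any such component contains the unique point of $\alpha$ where $y=t_I$. So among all the $U$ there is exactly one such component, and the claim follows.

In both cases $\pi f$ increases across the essential curve from the $a$-side to the $b$-side. All the other curves $\gamma_U$ bound small discs.

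**Step 5: removing the other curves.** Take a small disc $E$ whose boundary maps into a wall $\Delta_I$ and whose interior maps off all walls. Let $E'\subset\Delta_I$ be the disc bounded by $f(\partial E)$. Replace $E'$ in the wall by a parallel copy of $f(E)$. This removes $\partial E$, and any circles mapped into $E'$, from the preimage of the walls. It creates no new curves. Repeat, keeping $f$ fixed, until only essential curves remain.

By induction, the modified $I$-th wall stays in $\pi^{-1}(X_I)$, where $X_I$ is a fixed ball of radius $Cd$ about $t_I$. Each sphere $f(E)\cup E'$ bounds a ball in $M\cong\mathbb R^3$. This ball lies in $H\cap\pi^{-1}(X_I)$, since both sets have connected unbounded complement. It misses the other walls and the rest of $\Delta_I$, since these reach $\partial H$. So each replacement is an isotopy of the wall system relative to $\partial H$, supported near that ball.

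Compose $f$ with the inverse of the resulting homeomorphism of $H$. The walls are then back in their original positions.

The walls cut $H$ into chambers whose $\pi$-images have diameter at most $2d$. A point either stays in its chamber, or ends in a chamber adjacent to the last wall that swept over it. Hence $\pi f$ has changed by at most $Cd$.

The preimage of the walls now consists of one essential curve in each band of a subfamily, the *retained* bands. All rectangular bands are retained.

**Step 6: parametrization.** For a retained band $B$ of $I$, put $B_1=B\cap S_1$. By the choice of cells, $y(B_1)$ lies in a subtree of $K^1$ containing $I$. Let $y_B:B_1\to I$ be $y$ followed by the nearest-point retraction in that tree. Then
$$\nabla y_B=\mathbf 1_{\{y\in\operatorname{int}I\}}\nabla y,$$
and $y_B$ is within $O(\kappa)$ of $a$ and $b$ on the respective long sides. Approximate $y_B$ by a PL map $w_B:B_1\to I$, in $W^{1,p}(B_1)$ and in $W^{1,p}$ of the short sides.

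Let $s\in I$ be a non-vertex value of $w_B$ that is not within $O(\kappa)$ of $a$ or $b$. Then $\{w_B=s\}$ separates the long sides, so it has an essential component. Select the essential component nearest the $a$-side. The selected curves are ordered monotonically in $s$. Over any closed interval $I'$ of such values they form a PL product sub-band, on which $w_B$ is the projection to $I'$.

Choose finitely many disjoint intervals $I'$, the same for all bands of $I$. For small $\kappa$, their total length in each edge $e$ can be taken greater than $(1-\theta)|e|$.

Isotope $f$ to be a product near each wall. Then stretch this product neighbourhood along the edge until it fills $I\times e^*$. Now $(\pi f)^{-1}(I')$ consists of one essential product sub-band in each retained band of $I$. These sub-bands have the same order and coorientation as those selected from $w_B$.

Stretch thin collars of $\partial S_1$ across the rings to obtain a PL homeomorphism $S_1\to S_0$ that takes each $B_1$ onto $B$. Adjust it inside each retained band so that it matches the two families of sub-bands, level by level. This is possible because the complementary pieces are annuli or rectangles.

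Compose this homeomorphism with $f$, and extend over each $D_j$ by coning onto $\sigma_j\times\{h_j\}$. The result is a PL embedding $F:S\to M$ with $|\pi F-y|\le Cd$. On the selected sub-bands $\pi F=w_B$, and on the rest of $S_1$ the map $\pi F$ avoids all the $I'$.

Let $\Lambda$ map each edge $e$ monotonically onto itself, with constant slope $\lambda_e\le(1-\theta)^{-1}$ on the intervals $I'$ and slope zero elsewhere. Extend it to a collapse by (P4), using the identity on edges outside $K$. Then $y'=\Lambda\circ\pi\circ F$ lies in $\mathcal S$, by (2) and (P2).

Put $\lambda=\lambda_e\mathbf 1_{\{y\in\operatorname{int}I\}}$ on the selected sub-bands and $\lambda=0$ elsewhere. Then $\nabla y'-\lambda\nabla y$ equals $\lambda_e(\nabla w_B-\nabla y_B)$ on the sub-bands and vanishes on the rest of $S_1$. The same holds for tangential derivatives on $\partial S_1$. Conclusions 1–3 follow. ∎

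## 5. Proof of Theorem A′

### 5.1 Maps into a polyhedron

Suppose first that $y\in\mathcal U$ takes values in a 2-dimensional polyhedron $K_0$. Enlarge $K_0$ to a finite connected union of triangles of a triangulation of $\mathbb R^3$. Constants may depend on $K_0$.

Divide each triangle into three quadrilaterals by joining its barycentre to the midpoints of its edges. Identify each quadrilateral $X$ with $P=[0,1]^2$ by a chart that is affine on both sides of the diagonal $z_1=z_2$. On $V_X=y^{-1}(\operatorname{int}X)$, let $u$ denote $y$ in this chart.

**Good triangles.** Fix a small $\nu$ with $1/\nu\in\mathbb N$, and put $P_\nu=[\nu,1-\nu]^2$. By (P3), choose $L$ so that in every chart, outside a set of area less than $\nu^2$, each value is regular, has at most $L$ preimages, and satisfies $|\nabla u|,|(\nabla u)^{-1}|\le L$ at them.

Fix a small $\eta>0$, and take $\delta$ with $\nu/\delta\in\mathbb N$. Call a lattice triangle $T\subset P_\nu$ *good* if the following holds. There are at most $L$ disjoint flat discs $U_i\subset V_X$ of radius $4L\delta$, and affine maps $\ell_i$ taking their centres into $T$, with $|\nabla\ell_i|,|(\nabla\ell_i)^{-1}|\le L$ and
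$$u^{-1}(T)\subset\bigcup_iU_i,\qquad \sup_{U_i}|u-\ell_i|\le\eta^2\delta,\qquad \int_{U_i}|\nabla u-\nabla\ell_i|^p\le\eta^2\delta^2 .\tag{3}$$
By differentiability and compactness, each of the regular values above that lies in $P_\nu$ belongs only to good triangles once $\delta$ is small. So for small $\delta$, the other triangles have total area at most $\nu^2$.

Apply Lemma 2 to $P_\nu$ with those other triangles marked. Rescale the image onto $P$ by the factor $a=(1-26\nu)^{-1}$, and call the resulting map $\Phi$. On $P\setminus P_\nu$, interpolate linearly along rays from the centre between $\Phi|_{\partial P_\nu}$ and the identity on $\partial P$.

Then $\Phi$ is $C$-Lipschitz, moves points by at most $C\nu$, and sends this collar into $\partial P$. It is a uniform limit of homeomorphisms fixing $\partial P$: use homeomorphisms of $P_\nu$ onto slightly smaller squares and interpolate in the same way.

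The rescaled lattices match along the sides of the quadrilaterals. They form a subdivision $K$ of $K_0$, which extends to $\mathbb R^3$ by coning.

Write $T_s$ for the copy of a triangle $T$ scaled by $s$ about its barycentre. On each triangle $\sigma$ of $K$, let $R$ dilate $\sigma_{1-2\eta}$ onto $\sigma$ and project the remainder radially onto $\partial\sigma$. By (P1) and (P4),
$$\tilde y=R\circ\Phi\circ y\in\mathcal U .$$

**Checking the hypotheses of Proposition 4.** Here $o(1)$ refers to $\eta\to0$ with $L$ fixed, uniformly in $\delta$ and in the triangles.

Each triangle $\sigma$ of $K$ comes from one good triangle $T$. For each corresponding $\ell_i$, put $D=\ell_i^{-1}(T_s)$. By (3) and Fubini's theorem, we can choose $s\in(1-\frac32\eta,1-\frac12\eta)$ so that $u|_{\partial D}\in W^{1,p}$ and
$$\int_{\partial D}|\partial_\tau u-\partial_\tau\ell_i|^p=o(1)\,\delta .$$
The uniform bound in (3) has these consequences for small $\eta$:

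- $u(D)\subset\operatorname{int}T$, so all the triangles $D$ are disjoint.
- $\tilde y$ maps the complement $S_1$ of their interiors into $K^1$.
- (H1) holds, with the continuum $\ell_i^{-1}(T_{1/2})$.
- The *margins* $u^{-1}(\operatorname{int}T)\cap S_1$, for these $T$, have total area $o(1)$.

Let $\hat\ell:D\to\sigma$ be the affine homeomorphism whose gradient in the chart is $(a/s)\nabla\ell_i$. Near $\partial\sigma$, radial projection is Lipschitz, and it is smooth away from three rays with scale-invariant bounds. Hence
$$\int_{\partial D}|\partial_\tau\tilde y-\partial_\tau\hat\ell|^p=o(1)\,\delta .\tag{4}$$
Thus $\tilde y|_{\partial D}$ covers $\partial\sigma$ and has length $(1+o(1))|\partial\sigma|$. At most $CL$ of the triangles $D$ are attached to any edge. So (H2) holds with $\theta=o(1)$.

**Estimates.** Apply Proposition 4 to $\tilde y$, with $\varepsilon$ small depending on $\delta$ and $\eta$, to obtain $y'$ and $\lambda$.

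The curve $y'|_{\partial D}$ has length exactly $|\partial\sigma|$, and $\lambda\le1+o(1)$. By (4), $\lambda$ therefore tends to $1$ in mean on $\partial D$, and (4) also holds with $y'$ in place of $\tilde y$. So $y'-\hat\ell$ is within $o(1)\delta$ of a constant on $\partial D$. That constant is itself $o(1)\delta$, because both maps have image $\partial\sigma$.

Since $y'$ is a cone on $D$, it follows that $\int_D|\nabla y'-\nabla\hat\ell|^p=o(1)|D|$. Writing $u'$ for $y'$ in the chart, we get
$$\sum_D\int_D|\nabla u'-a\nabla u|^p=o(1).$$
On $S_1$ we use conclusion 2 of the proposition. There $|\nabla\tilde y|\le C|\nabla y|$. Moreover $\tilde y=\Phi\circ y$ off the margins, and $\tilde y=y$ outside $\bigcup V_X$.

Now let $\nu\to0$, choosing $L,\eta,\delta,\varepsilon$ in that order for each $\nu$. We obtain $y_n\in\mathcal S$ with values in $K_0$, converging uniformly to $y$, and functions $e_n\to0$ in $L^p(S)$ such that:

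- $|\nabla y_n|\le C|\nabla y|+e_n$ on $S$;
- $|\nabla y_n|\le|\nabla y|+e_n$ outside $\bigcup V_X$;
- in each chart the sequence is dominated on $V_X$, because $\Phi$ is $a$-Lipschitz for $|\cdot|_\infty$ on $P_\nu$.

**Strong convergence.** Outside $\bigcup V_X$, the gradients converge strongly by uniform convexity. On the preimage of a diagonal we have $\nabla u^1=\nabla u^2$ a.e., so the gradients converge in measure there by (1) and (P2).

In each chart apply Lemma 3 with a new $\varepsilon>0$, taking $O$ to be the open square minus its diagonal. By (P4), the resulting maps extend to one $C$-Lipschitz collapse $\Theta$ of $\mathbb R^3$. Then $\Theta\circ y_n\in\mathcal S$, and Vitali's convergence theorem gives
$$\limsup_n\|\Theta\circ y_n-y\|_{1,p}\le C\varepsilon+C\|\nabla y\|_{L^p(Z)},\qquad|Z|\le C\varepsilon .\tag{5}$$
Hence $y\in\mathcal S$.

### 5.2 General maps

Let $y=(u,y^3)\in\mathcal U$, with $u$ valued in $\mathbb R^2$. We first flatten most of the image.

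**Claim.** *For each $\varepsilon>0$ there is a collapse $F(z)=(z',z_3-w(z))$ with $\|w\circ y\|_{1,p}<\varepsilon$ and $F(y(S))\subset\Pi\cup(E\times\mathbb R)$. Here $\Pi$ is a 2-dimensional polyhedron and $E$ is compact with $|E|\le2\varepsilon$.*

*Proof.* Let $A$ be the set of regular values in $u(S)$ at whose preimages $|\nabla y^3(\nabla u)^{-1}|\le L$. Choose $L$ so that $|u(S)\setminus A|<\varepsilon$.

Let $Q$ be a square of small side $r$ centred at a point of $A$. Over $Q$, the set $y(S)$ lies within $o(r)$ of a fixed finite number of affine graphs of slope at most $L$. Lemma 1 gives a function $w_Q=o(r)$ with $\partial_3w_Q=1$ near that part of $y(S)$.

The function $\min\{w_Q,\operatorname{dist}_\infty(z',\mathbb R^2\setminus Q)\}$ vanishes outside $Q\times\mathbb R$. It still has vertical derivative $1$ near the part of $y(S)$ over a closed concentric square of side $r-o(r)$.

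Sum these functions over finite Vitali families of small disjoint squares. We obtain uniformly Lipschitz PL functions $w_k\to0$ uniformly, with $\partial_3w_k\le1$. Moreover $\partial_3w_k=1$ near $y(S)\cap(A_k\times\mathbb R)$, where $A_k$ is compact and $|A\setminus A_k|<2^{-k}\varepsilon$.

By Mazur's lemma, some convex combination $w$ has $\|w\circ y\|_{1,p}<\varepsilon$. The PL map $F$ has rank two on a neighbourhood of $y(S)\cap(\bigcap_kA_k\times\mathbb R)$. The part of $y(S)$ outside this neighbourhood is compact and projects into $u(S)\setminus\bigcap_kA_k$. This proves the claim. ∎

Apply the claim with $\varepsilon=1/n$ to get $w_n$ and $E_n$. In a square containing $u(S)$ in its interior, mark the triangles of a sufficiently fine lattice that meet $E_n$. Lemma 2 gives maps $\Psi_n\to\mathrm{id}$ that send $E_n$ into a graph. Then
$$y_n=(\Psi_n\circ u,\ y^3-w_n\circ y)$$
lies in $\mathcal U$ by (P1), and takes values in a 2-dimensional polyhedron. By §5.1, $y_n\in\mathcal S$.

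The third components converge strongly, and $\Psi_n\circ u$ is dominated. Take $\Theta$ from Lemma 3 and compose $y_n$ with the collapse $\Theta\times\mathrm{id}$. Estimate (5) holds again, so $y\in\mathcal S$. This proves Theorems A′ and A. ∎

## 6. Proof of Theorem B

### The density

Following Pipkin's treatment of wrinkling [Pi], define
$$\widehat W(A)=\inf\{W(B|b):\ B^TB-A^TA\text{ is positive definite},\ b\in\mathbb R^3\}.$$
This function is upper semicontinuous and nondecreasing in $A^TA$. Taking $B=(1+\varepsilon)A$ shows $\widehat W\le W_0$. Taking $B^TB=A^TA+I$ and $b=(B_1\times B_2)/|B_1\times B_2|^2$ shows $\widehat W(A)\le C(1+|A|^p)$.

Let $\mathbb D$ be the closed unit disc. By Dacorogna's formula [Da, Theorem 6.9], the quasiconvex envelope of $\widehat W$ is
$$Q\widehat W(A)=\inf\Big\{\frac1{|\mathbb D|}\int_{\mathbb D}\widehat W(\nabla\varphi):\ \varphi\text{ Lipschitz},\ \varphi(x)=Ax\text{ on }\partial\mathbb D\Big\}.\tag{6}$$
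It is continuous and has $p$-growth.

If $n$ is a unit vector normal to the range of $A$, then
$$(A\pm n\otimes m)^T(A\pm n\otimes m)=A^TA+m\otimes m .\tag{7}$$
By frame indifference, $W_0(B)$ depends only on $B^TB$. Using (7) twice shows that every finite rank-one convex function below $W_0$ is below $\widehat W$. Hence $Q\widehat W=QW_0$.

### Compactness and lower bound

A bound on the energy bounds $\nabla y_h$ in $L^p$ and gives $\|\partial_3y_h\|_p\le Ch$. This proves compactness, and shows that every limit $y$ is independent of $x_3$.

The function $F\mapsto QW_0(F_1|F_2)$ is quasiconvex, has $p$-growth, and lies below $W$. Weak lower semicontinuity gives $\liminf\mathcal E_h(y_h)\ge\int_\omega QW_0(\nabla y)$.

By Fubini's theorem, some slices $y_h(\cdot,t_h)$ are bounded in $W^{1,p}(\omega)$ and converge to $y$ in $L^p$. They are injective, and they converge uniformly because $p>2$. So $y\in\mathcal N(\omega)$.

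### Upper bound

Let $\mathcal E^+$ be the Γ-upper limit, which is lower semicontinuous in $L^p$. Let $g$ be a PL embedding of a polygonal neighbourhood $\omega'$ of $\bar\omega$.

**Step 1: $\mathcal E^+(g)\le\int_\omega W_0(\nabla g)$.** Extend $g$ to an orientation-preserving PL embedding $Y$ of $\omega'\times[0,1]$, affine on the tetrahedra of a triangulation. On the tetrahedron over a bottom triangle $T$ we have $Y(x',s)=g(x')+sb_T^0$.

Choose $b_T$ almost attaining $W_0(\nabla g|_T)$, and put $\zeta_T=(\nabla g|b_T^0)^{-1}b_T$. Its third component is positive. Let $0\le\chi\le1$ be smooth and compactly supported in the open triangles. The map
$$X(x',s)=(x',s)+s\chi(x')(\zeta_T-e_3)$$
is the identity on $s=0$ and has invertible differential there. It is therefore injective for small $s$.

Thus $y_h(x)=Y(X(x',hx_3))$ is injective for small $h$. On the support of $\chi$ it equals $g+hx_3((1-\chi)b_T^0+\chi b_T)$. As $h\to0$, the rescaled gradients eventually lie in a compact subset of $\{\det>0\}$ that does not depend on $\chi$. They equal $(\nabla g|b_T)$ a.e. where $\chi=1$. Letting $\{\chi=1\}$ exhaust the triangles proves the bound.

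**Step 2: $\mathcal E^+(y)\le\int_\omega\widehat W(\nabla y)$ for all $y\in\mathcal N(\omega)$.** On each triangle $T$ of $g$, let $n$ be a unit normal to $g(T)$ and choose $m\in\mathbb R^2$. Add to $g$ the wrinkle
$$n\,\min\{k^{-1}\operatorname{dist}(k\,m\cdot x,\mathbb Z),\ s\operatorname{dist}(x,\partial T)\}.$$
For small $s$ the result is a PL embedding, because the modified triangles are graphs inside thin pyramids that meet only along their bases.

By (7), this adds $m\otimes m$ to the metric outside a set of area $O(1/k)$. On that set the metric stays bounded and does not decrease.

Doing this twice, we can realize any prescribed metric $B_T^TB_T>\nabla g^T\nabla g$ on each triangle, up to a set of arbitrarily small area on which $W_0$ stays bounded. Step 1 and lower semicontinuity give $\mathcal E^+(g)\le\int_\omega\widehat W(\nabla g)$.

Since $\widehat W$ is upper semicontinuous with $p$-growth, Theorem A extends this bound to all of $\mathcal N(\omega)$.

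**Step 3: removing self-crossings from the test maps in (6).** Let $A$ have rank two, and let $\varphi$ be admissible in (6). Consider the maps $\psi:\mathbb D\to\operatorname{range}A$ satisfying
$$\psi(x)=Ax\text{ on }\partial\mathbb D,\qquad\nabla\psi^T\nabla\psi\le\nabla\varphi^T\nabla\varphi\ \text{ a.e.}$$
This class is convex and weakly compact in $W^{1,2}$, and consists of Lipschitz maps. It contains the orthogonal projection of $\varphi$ onto the range of $A$. Let $\psi$ minimize the Dirichlet integral in it.

For every line $l$ in the range of $A$, each component of $\mathbb D\setminus\psi^{-1}(l)$ meets $\partial\mathbb D$. Otherwise, projecting $\psi$ onto $l$ on that component would preserve the constraints and strictly lower the integral. A map with this property is called a *saddle map*. In particular $\psi(\mathbb D)\subset A\mathbb D$.

Petrunin and Stadler [PS] proved that a saddle map $\mathbb D\to\mathbb D$ whose boundary restriction is a monotone map onto $\partial\mathbb D$ is itself monotone, meaning that its fibres are connected. So $\beta=A^{-1}\psi$ is monotone. By Youngs' theorem [Yo], it is a uniform limit of homeomorphisms of $\mathbb D$ that fix the boundary. Moreover,
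$$\widehat W(A\nabla\beta)\le\widehat W(\nabla\varphi)\quad\text{a.e.}$$

**Step 4: conclusion.** On each triangle $T$ of $g$, take $\varphi$ almost optimal in (6) for $A=\nabla g|_T$, and construct $\beta$ as in Step 3. Almost fill $T\cap\omega$ with finitely many disjoint discs of radius at most $1/k$. Let $\beta_k$ be a rescaled copy of $\beta$ on each disc and the identity elsewhere.

Then $g\circ\beta_k\in\mathcal N(\omega)$ and $g\circ\beta_k\to g$ uniformly. Step 2 and lower semicontinuity give
$$\mathcal E^+(g)\le\int_\omega QW_0(\nabla g).$$
Finally, $QW_0$ is continuous with $p$-growth, so Theorem A extends this inequality to every $y\in\mathcal N(\omega)$. ∎
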